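# Symplectic foliations on the seven-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S^7$, and every exotic 7-sphere, carries a smooth codimension-one foliation with symplectic leaves. Equivalently, it carries a regular Poisson structure of corank one. The same holds for every closed 2-connected 7-manifold that bounds a parallelizable manifold, and for every closed simply connected almost contact 5-manifold.

## 1. Introduction

A *symplectic foliation* is a smooth cooriented codimension-one foliation together with a smooth 2-form whose restriction to each leaf is symplectic. Every odd-dimensional sphere has a codimension-one foliation. Which spheres have a symplectic foliation is a basic existence problem in Poisson geometry. The best previous results known to us are these.

* On $S^3$, the Reeb foliation is symplectic for any leafwise area form.
* On $S^5$, Mitsumatsu [Mi] proved that Lawson's foliation is symplectic. Kasuya, Kodama, Mitsumatsu and Mori [KKMM] gave a second proof, using a singular $T^2$-fibration $S^5\to S^3$.
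* Gironella and Toussaint [GT] constructed symplectic foliations on many simply connected almost contact 5-manifolds. Their list includes all those with $b_2\ge2$, but no non-spin manifold with $b_2=1$. In dimensions at least 7 they proved a general existence theorem for the weaker *conformal* symplectic foliations. They record the problem for $S^{2n+1}$, $n\geq 3$, as open.

We settle the case $n=3$.

**Theorem A.** *The standard sphere $S^7$, and every homotopy 7-sphere, admits a symplectic foliation.*

**Theorem B.** *Every closed 2-connected 7-manifold that bounds a parallelizable manifold admits a symplectic foliation. In particular, so does the link of every isolated hypersurface singularity in $\mathbb C^5$.*

The same argument completes the simply connected case in dimension five.

**Theorem C.** *A closed simply connected 5-manifold admits a symplectic foliation if and only if it is almost contact.*

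We also obtain 2-connected examples in every odd dimension at least 5 (Propositions 4.2 and 5.1). We do not settle the problem for spheres of dimension 9 or more.

**Method.** We follow Porti and Rubio [PR] in using surgery in cosymplectic regions, as they do to construct $B_3$-structures on 3-manifolds. They use an open book to pass to a cosymplectic mapping torus, fill in with a model on a solid torus, and perform surgeries in parallel pairs of opposite sign so that an unwanted effect cancels.

Here the page is a singular torus fibration over a disc, and the solid-torus model is a Reeb component. In dimension seven the singular fibres lie over the vertices of a pentagon. Its five diagonals carry Lagrangian 3-spheres, and surgery on these, performed in cosymplectic regions, gives a homotopy sphere. Cancelling pairs of parallel surgeries then give Theorems B and C.

We use three further ideas from the literature. Pulling back a foliation along a singular fibration, by the argument of Thurston and Gompf, appears in [KKMM, V]. Lagrangian surgery on foliations is due to Martínez Torres [MT]. Our open book is modelled on the moment-angle manifold of a polygon [BP], with each corner traded for a nodal fibre as in [Sy].

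## 2. A local model

**Lemma 2.1.** *There are a complex surface $N$, a proper holomorphic map $q:N\to\Delta$ onto a disc about $0$, a holomorphic circle action preserving $q$, and a closed invariant 2-form $\eta_N$, with the following properties.*

1. *The map $q$ has one critical point. It is nondegenerate and lies over $0$.*
2. *Over $\Delta\setminus0$, $N$ is a flat bundle with fibre $\mathbb R^2/\mathbb Z^2$. The fibre coordinates change by $(a,b)\mapsto(a+b,b)$ on crossing the positive real axis counterclockwise. The circle acts by translating $a$.*
3. *The form $\eta_N$ is Kähler near $q^{-1}(0)$ and positive on the fibres. It equals $da\wedge db$ outside the preimage of a smaller disc.*

*Proof.* Take the Tate curve. Its fibre over $q=e^{2\pi\sqrt{-1}\zeta}$ is $\mathbb C^*/q^{\mathbb Z}=\mathbb C/(\mathbb Z+\zeta\mathbb Z)$, and its central fibre is nodal. Write points of the fibre as $a+b\zeta$. The action of $S^1\subset\mathbb C^*$ extends over the central fibre. This gives (1) and (2).

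The surface embeds in $\mathbb{CP}^2\times\Delta$. By averaging, it has an invariant Kähler form $\kappa$ whose fibres have area 1.

The second real homology of $q^{-1}(\Delta\setminus0)$ is spanned by a fibre and the torus $\{b=0,\ |q|=\mathrm{const}\}$. Both $\kappa$ and $da\wedge db$ have integral 1 on the first and 0 on the second. For $\kappa$, note that this torus is swept out by the circle action from a loop in the zero section, and that loop bounds a disc in $N$.

Hence $\kappa=da\wedge db+d\beta$ off the central fibre, with $\beta$ invariant. Put
$$\eta_N=da\wedge db+d\big(\chi(|q|)\beta\big),$$
where $0\le\chi\le1$ has small support and equals 1 near 0. On each fibre this is a convex combination of two positive forms. ∎

The $\eta_N$-orthogonal complements of the fibres define a parallel transport. Over each ray from $0$ it gives a *Lefschetz thimble*, a smooth disc on which $\eta_N$ vanishes [Se, §1]. By invariance, the thimble meets each smooth fibre over the ray in an orbit $\{b=\mathrm{const}\}$. Where $\eta_N=da\wedge db$, this constant does not vary along the ray.

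## 3. An open book

### Linear data

Let $g\ge1$ and $m=2g+1$, and take indices modulo $m$. Let $e_j$ be the standard basis of $\mathbb Z^m$, with coordinates $x_j$. Set
$$\alpha=\sum_j x_j,\qquad V=\mathbb Z^m\cap\ker\alpha,\qquad v_i=e_{i+1}-e_i,\qquad \lambda_i=x_i+x_{i+1}.$$
The $v_i$ generate $V$, with the single relation $\sum v_i=0$. We have $\lambda_i(v_{i-1})=1$ and $\lambda_i(v_{i+1})=-1$, and $\lambda_i(v_j)=0$ otherwise. Therefore
$$\Omega(v_i,\cdot)=\lambda_i|_V$$
defines a skew form on $V$. In the basis $v_0,\dots,v_{2g-1}$ it is tridiagonal with Pfaffian $\pm1$, so it is unimodular.

Define $A_i(x)=x+\lambda_i(x)v_i$. This map preserves $\alpha$, preserves $\Omega$ on $V$, and satisfies
$$A_ie_i=e_{i+1}.\tag{1}$$

Let $V_i'\subset V$ be the $\Omega$-complement of $\langle v_i,v_{i-1}\rangle$. Then
$$\mathbb Z^m=\mathbb Zv_i\oplus\mathbb Zv_{i-1}\oplus V_i'\oplus\mathbb Ze_{i+2}.$$
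In the corresponding coordinates $(a,b,y,t)$,
$$A_i(a,b,y,t)=(a+b,b,y,t),\qquad \lambda_i=b,\qquad\alpha=t,\qquad \Omega=da\wedge db+\Omega|_{V_i'}.\tag{2}$$

Write $T=\mathbb R^m/\mathbb Z^m$, and let $F\cong T^{2g}$ be the kernel of $\alpha:T\to\mathbb R/\mathbb Z$.

### The mapping torus

Let $D$ be a closed disc. Let $\Pi$ be a concentric regular $m$-gon in its interior, with vertices $q_0,\dots,q_{m-1}$ in counterclockwise order. Cut $D$ along the outward radial segments $c_i$ from $q_i$ to $\partial D$. Let $I_j\subset\partial D$ be the arc between $c_{j-1}$ and $c_j$.

Take the trivial $T$-bundle over the cut disc. Identify the point $x$ just before $c_i$, in the counterclockwise sense, with the point $A_ix$ just after it. This gives a flat bundle over $D\setminus\{q_i\}$.

By (2), we can complete it over a small disc $\Delta_i$ about $q_i$ with $N\times T^{2g-2}\times S^1$, taking $c_i$ as the positive real axis. Call the resulting compact manifold $X\to D$.

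The function $\alpha$ defines a fibration $X\to\mathbb R/\mathbb Z$. Let $P$ be its zero fibre. Then $P\to D$ has regular fibre $F$. It carries a closed 2-form $\eta_P$, equal to $\Omega$ in the flat charts outside the $\Delta_i$, and to $\eta_N+\Omega|_{V_i'}$ over $\Delta_i$.

By (1), the vectors $e_j$ over the arcs $I_j$ fit together into one vertical vector field $e$ near $\partial X$. By a partition of unity on $D$, choose a vertical vector field $\sigma$ on $X$ such that:

* $\sigma$ is translation invariant on each regular fibre, and $d\alpha(\sigma)=1$;
* $\sigma=e$ near $\partial X$, and $\sigma=e_{i+2}$ over $\Delta_i$.

Let $\phi:P\to P$ be its time-one map. The flow identifies $X$ with
$$P\times[0,1]\big/\,(y,1)\sim(\phi(y),0).$$
The map $\phi$ translates each regular fibre. It is the identity over the $\Delta_i$ and near $\partial P$, because $\sigma$ is integral there.

### Closing up

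Define the open book
$$Z=Z_m=X\cup(\partial P\times D^2),$$
a closed manifold of dimension $2g+3$. The projection $P\to D$ induces a smooth map
$$\pi:Z\longrightarrow S^3=(D\times S^1)\cup(\partial D\times D^2).$$
Write $t$ for the coordinate on $S^1=\mathbb R/\mathbb Z$, and call a set *horizontal* if $t$ is constant on it. Orient $S^3$ as $D\times S^1$. The critical values of $\pi$ form the link $C=\bigcup_i\{q_i\}\times S^1$, oriented by $t$.

Choose a smooth $f:[0,1]\to[0,1]$ equal to 0 on $[0,\frac12]$ and to 1 on $[\frac34,1]$. On $X$ put
$$\eta=(1-f(t))\,\eta_P+f(t)\,\phi^*\eta_P.$$
Near $\partial X$ this form is pulled back from $\partial P$, so it extends over $\partial P\times D^2$ by pullback.

Let $D'\subset \operatorname{int}D$ be a concentric disc containing the $\Delta_i$ and the projection of the support of $\phi$. Put $E=D'\times[\frac12,\frac34]$. The form $\eta$ has three properties.

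* **(P1)** It restricts to $\Omega$ on each fibre of $\pi$ outside the tubes $\Delta_i\times S^1$, since translations preserve $\Omega$.
* **(P2)** Over each tube, $Z=N\times T^{2g-2}\times S^1$, $\pi=(q,t)$, and $\eta=\eta_N+\Omega|_{V_i'}$.
* **(P3)** It is closed outside $\pi^{-1}(E)$. Over $E$, the form $d\eta$ is divisible by $dt$.

## 4. Foliations and surgery

A *box* is an orientation-preserving embedding $R\times[-1,1]\to S^3$, with $R$ a closed disc, that meets $C$ only in upward-oriented segments $\{r\}\times[-1,1]$ with $r\in\operatorname{int}R$. Its *levels* are the discs $R\times\{s\}$. For example, $E$ is a box.

**Lemma 4.1.** *Given finitely many disjoint boxes, there is a cooriented foliation $\mathcal G$ of $S^3$ that is positively transverse to $C$ and restricts on each box to the foliation by levels.*

*Proof.* On $\partial D\times D^2$ use an angle $\varphi$ on $\partial D$ and polar coordinates $(r,t)$ on $D^2$. Consider
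$$\theta=f_1(r)\,dt+f_2(r)\,dr+f_3(r)\,d\varphi.$$
Choose $(f_1,f_2,f_3)$ nowhere zero, equal to $(1,0,0)$ near $r=1$ and to $(0,0,1)$ near $r=0$, with $f_1$ and $f_3$ having disjoint supports. Then $\theta\wedge d\theta=0$. Extending $\theta$ by $dt$ over $D\times S^1$ gives a foliation of $S^3$.

It now suffices to find an ambient isotopy that makes $C$ a closed braid in $D\times S^1$ and puts the boxes there with horizontal levels. This is Alexander's braiding argument [A], performed away from the boxes.

In detail, regard $t$ as the angle about an axis in $\mathbb R^3$, and project along that axis. The boxes are disjoint balls. So we can move them to small boxes of the required form, with disjoint projections that the rest of $C$ does not cross. Make the rest of $C$ polygonal and generic.

Take a segment along which $t$ decreases, and divide it into pieces with at most one crossing each. Replace each piece by the other two sides of a triangle around the axis, passing over or under the whole diagram, boxes included. This isotopy fixes the boxes and reduces the number of decreasing segments. Repeat, and finally smooth the corners. ∎

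Theorem A uses only boxes of the form $D'\times[t_1,t_2]$, for which no isotopy is needed.

**Proposition 4.2.** *Let $\mathcal G$ be positively transverse to $C$ and horizontal on $E$. Let $\nu$ be a 2-form on $S^3$ that is positive on its leaves. For large $K$, the pair*
$$\pi^*\mathcal G,\qquad \omega=\eta+K\pi^*\nu$$
*is a symplectic foliation of $Z$.*

*Proof.* The map $\pi$ is a submersion off $\pi^{-1}(C)$. Over $C$, the image of $d\pi$ contains $TC$. So $\pi$ is transverse to $\mathcal G$, and $\pi^*\mathcal G$ is a smooth foliation.

By (P3), $d\eta$ vanishes on its leaves. So does $\pi^*d\nu$, because each leaf maps to a surface. Thus $\omega$ is leafwise closed.

Near $C$, a leaf of $\mathcal G$ is locally a graph over a small disc about $q_i$. By (P2), its preimage is an open subset of $N\times T^{2g-2}$, on which
$$\omega=(\eta_N+Kq^*\mu)+\Omega|_{V_i'}$$
for a positive area form $\mu$. The bracket is a Kähler form plus a semipositive $(1,1)$-form. So $\omega$ is leafwise nondegenerate over a fixed neighbourhood of $C$, for all $K\ge0$.

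Elsewhere, on the leaves,
$$\omega^{g+1}=\eta^{g+1}+(g+1)K\,\eta^g\wedge\pi^*\nu .$$
The last form is nowhere zero, since $\eta$ is nondegenerate on the fibres. By compactness it dominates for large $K$. ∎

### Lagrangian spheres

For the rest of this section let $g\in\{1,2\}$ and $n=g+1$, so that $\dim Z=2n+1$. Over
$$\mathcal O=\Big(\operatorname{int}\Pi\setminus\bigcup\Delta_i\Big)\times(0,\tfrac12)$$
we have $Z=F\times\mathcal O$ and $\eta=\Omega$.

An *arc of type $i$* is a smooth embedded arc $\gamma\subset\Pi\times(0,\frac12)$ with endpoints on $C$. It lies in $\mathcal O$, except for two horizontal radial end segments in the tubes. We require:

* if $g=1$, both ends lie over $q_i$, and the end segments point towards the centre of $\Pi$;
* if $g=2$, the ends lie over $q_{i-1}$ and $q_{i+1}$, and the end segments lie over the diagonal $q_{i-1}q_{i+1}$.

We attach to each type a Lagrangian affine torus $T_i\subset F$.

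If $g=1$, let $T_i$ be the circle, parallel to $v_i$, in which the thimble over either end segment meets $F$.

If $g=2$, let $b_-$ and $b_+$ be the constant values of $b$ on the thimbles at $q_{i-1}$ and $q_{i+1}$. Put
$$T_i=\{x\in F:\ \lambda_{i-1}(x)=b_-,\ \lambda_{i+1}(x)=b_+\}.$$
The vectors $v_{i-1},v_{i+1}$ span a Lagrangian direct summand of the unimodular lattice $V$. So $T_i$ is a single coset of the 2-torus they span. In the coordinates (2) at either end, it is the product of the vanishing circle with a circle in $T^{2g-2}$.

Take $T_i\times(\gamma\cap\mathcal O)$ and cap each end by the thimble, multiplied by this last circle when $g=2$. Call the resulting closed submanifold $L_\gamma$. For $g=1$ it is $S^2$. For $g=2$ it is a union of two solid tori whose meridians $v_{i-1},v_{i+1}$ form a basis of $H_1(T_i)$, so it is $S^3$.

By construction $\eta$ vanishes on $L_\gamma$. So does $\pi^*\nu$ for every $\nu$, since $\pi(L_\gamma)$ is an arc.

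Any $2g$ of the vectors $v_j$ form a basis of $V$. Hence, in both cases,
$$T_0\text{ and }T_1\text{ meet transversally in exactly one point of }F.\tag{3}$$

A *thickened arc* is such an arc together with a box in $D\times(0,\frac12)$ that contains it in the interior of the middle level. Let $U$ be the preimage of that open level. Then $L_\gamma$ is Lagrangian in $(U,\eta+K\pi^*\nu)$. It therefore has a compactly supported symplectic Dehn twist $\tau$ [Se, §1].

To *twist along $\gamma$* with sign $\pm$ means to cut $Z$ along $U$ and reglue by $\tau^{\pm1}$. We use the following standard fact [MT, §4]. Regluing by $\tau$ is surgery on the Lagrangian sphere, with a framing determined up to homotopy by the Lagrangian embedding. Regluing by $\tau^{-1}$ is the mirror image of this operation under reflection across $U$.

The framing varies continuously with $K$ and $\nu$, and under isotopies of thickened arcs. So its homotopy class does not depend on $K$ or $\nu$ and is preserved by such isotopies.

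**Proposition 4.3.** *Twist $Z$ along finitely many disjoint thickened arcs, with arbitrary signs. The resulting manifold admits a symplectic foliation.*

*Proof.* Apply Lemma 4.1 to these boxes and $E$. Choose $\nu$ so that on each box it is pulled back from $R$, and apply Proposition 4.2.

Over the box of an arc, $\omega$ is closed and $ds\wedge\omega^n\ne0$. That is, $(ds,\omega)$ is cosymplectic. Consider the vector field in $\ker\omega$ on which $ds=1$. Near the support of $\tau$, its flow gives product coordinates $U\times(-\delta,\delta)$ in which $\omega$ is pulled back from $U$.

The map $\tau^{\pm1}\times\mathrm{id}$ preserves both $ds$ and $\omega$. So the foliation and the form descend to the reglued manifold. ∎

## 5. The topology of $Z_m$

For $J\subset\mathbb Z/m$, let $c(J)$ be the number of maximal cyclic intervals of $J$.

**Proposition 5.1.** *The manifold $Z_m$ is 2-connected. For $0<k<m$,*
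$$H_{k+1}(Z_m;\mathbb Z)\cong\bigoplus_{|J|=k}\mathbb Z^{\,c(J)-1}.$$
*In particular $Z_3\cong S^5$ and $H_3(Z_5)\cong\mathbb Z^5$.*

*Proof.* Topologically, $Z$ is $X$ with the $e$-orbits in $\partial X$ collapsed. So $Z$ maps to $D$, with fibre $T/e_j$ over $I_j$. Here $T/e_j$ is the quotient by the circle in direction $e_j$.

Decompose $D$ into regular neighbourhoods $D_i\supset\Delta_i$ of the cuts, strips along the arcs $I_j$, and a central disc. This is a handle decomposition modelled on the vertices, edges and face of $\Pi$. Edge $j$ joins $q_{j-1}$ to $q_j$.

Up to homotopy, $N$ is a regular fibre with a thimble attached. So $X|_{D_i}$ is $T$ with $D^2\times T^{m-2}$ attached along the subtorus $\ker\lambda_i$, the disc bounding $v_i$. Collapsing the boundary circles replaces $T$ by $T/e_i$.

Since $\lambda_i(e_i)=1$, the attaching map $\ker\lambda_i\to T/e_i$ is an isomorphism. Thus $Z|_{D_i}\simeq D^2\times T^{m-2}$. The inclusion of a regular fibre is homotopy equivalent to the projection
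$$T\to T/\langle e_i,v_i\rangle=T/\langle e_i,e_{i+1}\rangle .$$

The description of $X$ also shows that $\pi_1(T)\to\pi_1(Z)$ is onto. Each $e_j$ dies over $I_j$, so $Z$ is simply connected.

Filter $Z$ by the preimages of the handles. The $k$-th row of the $E^1$ page is
$$\Lambda^k\mathbb Z^m\longrightarrow\bigoplus_j\Lambda^k(\mathbb Z^m/e_j)\longrightarrow\bigoplus_i\Lambda^k\big(\mathbb Z^m/\langle e_i,e_{i+1}\rangle\big),$$
in degrees $2,1,0$. The maps are the projections, with the incidence signs of $\Pi$.

This complex splits according to the monomials $e_J$. The $J$-summand is the cellular chain complex of $(\Pi,\Pi_J)$, where $\Pi_J$ is the union of the closed edges indexed by $J$. Its homology is:

* $\mathbb Z$ in degree 0, if $J$ is empty;
* $\mathbb Z$ in degree 2, if $J=\mathbb Z/m$;
* $\mathbb Z^{c(J)-1}$ in degree 1, otherwise.

There is no room for further differentials, and the formula follows. It gives $H_2=0$. For $m=3$ it shows that $Z_3$ is a homotopy 5-sphere, hence $S^5$. For $m=5$ there are five non-adjacent pairs $J$. ∎

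Now let $m=5$. Let $L_i$ be the sphere over a horizontal copy of the diagonal $q_{i-1}q_{i+1}$.

**Proposition 5.2.** *The classes of $L_0,\dots,L_4$ form a basis of $H_3(Z_5)$.*

*Proof.* We may isotope all the $L_i$ into $P\subset X$.

Choose an arc in $D$ from $I_j$ to $I_{j+2}$ that misses the cuts and the discs $\Delta_i$. Over it take the subtorus spanned by $e_j,e_{j+2},e_{j+3}$. At each end one circle of this torus collapses, so we obtain a 4-cycle $K_j$. Orient all cycles compatibly with the cyclic shift of indices. This shift preserves the orientation of $T$, since a 5-cycle is an even permutation.

The number $L_0\cdot K_j$ is the product of an intersection number in $D$ and one in $T$.

The diagonal $q_4q_1$, together with $c_4$ and $c_1$, separates $I_0\cup I_1$ from the other boundary arcs. So for $j=0,\dots,4$ the intersection numbers in $D$ are, up to a common sign,
$$(1,\,1,\,0,\,-1,\,-1).$$

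The intersection number in $T$ is $\det(v_4,v_1,e_j,e_{j+2},e_{j+3})$. Up to a sign independent of $j$, this is the coefficient of $e_{j-1}\wedge e_{j+1}$ in
$$v_4\wedge v_1=e_4\wedge e_1+e_0\wedge e_2+e_2\wedge e_4-e_0\wedge e_1 .$$
These coefficients are $(1,1,0,1,0)$.

Therefore $(L_i\cdot K_j)$ is, up to sign, the circulant matrix with first row $(1,1,0,-1,0)$. It is invertible over $\mathbb Z$, because
$$(1+x-x^3)(x-x^2+x^3)\equiv1\pmod{x^5-1}.$$
Since $H_3(Z_5)\cong\mathbb Z^5$, the $L_i$ form a basis. ∎

## 6. Proof of Theorem A

### Step 1: a homotopy sphere

Place the five diagonals at five different heights, so that the $L_i$ are disjoint. Twist along each of them. By Proposition 4.3 the result $\Sigma$ has a symplectic foliation.

Let $Z^\circ$ be the complement of tubular neighbourhoods of the $L_i$ in $Z=Z_5$. It is 2-connected, since the spheres have codimension 4. Consider the exact sequence
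$$H_4(Z)\to H_4(Z,Z^\circ)=\mathbb Z^5\to H_3(Z^\circ)\to H_3(Z)\to0.$$
The first map is intersection with the $L_i$, which is onto by the proof of Proposition 5.2. So $H_3(Z^\circ)\cong H_3(Z)$, and any push-offs of the $L_i$ form a basis of it.

Surgery attaches 4-cells along such push-offs, followed by 7-cells. Hence $\Sigma$ is 3-connected. By Poincaré duality it is a homotopy 7-sphere.

### Step 2: all smooth structures

Oriented homotopy 7-spheres form the group $\Theta_7\cong\mathbb Z/28$ [KM]. It is generated by the Brieskorn sphere $\Sigma_M=\Sigma(2,2,2,3,5)$ [Br].

Take new copies of $L_0$ and $L_1$ at one common, unused height. Their diagonals cross once. By (3), the spheres meet transversally in one point.

Let $W$ be a plumbing neighbourhood of their union in the leaf, and let $h=\tau_{L_0}\tau_{L_1}$, supported in $W$. Then $W$ is $S^3\times S^3$ minus an open disc. Up to isotopy, $(W,h)$ is the Milnor fibre and monodromy of the $A_2$ singularity
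$$w_0^3+w_1^2+w_2^2+w_3^2$$
(see [KS]). The next lemma is known in other forms (compare [Kr]); we include a proof.

**Lemma 6.1.** *Regluing along $W$ by $h^6$ changes the ambient 7-manifold by connected sum with $\pm\Sigma_M$.*

*Proof.* The polynomial is weighted homogeneous of degree 6. So $h^6$ is isotopic, relative to $\partial W$, to a diffeomorphism $\psi$ supported in a collar $S^5\times[0,1]$.

By general position we may assume that $\psi$ fixes an arc $\{\mathrm{pt}\}\times[0,1]$. Its normal derivative along the arc gives an element of $\pi_1SO(5)=\mathbb Z/2$.

The nontrivial element is realized by the collar twist that rotates one coordinate plane through a full turn. That twist is isotopic to the identity of $W$ relative to $\partial W$, because the rotation extends to a circle action on $W$. To see the extension, rotate one plane in the first factor of $S^3\times S^3$ and remove an invariant disc about a fixed point.

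So we may assume that $\psi$ is the identity near the arc. It is then supported in a 6-disc. Regluing by such a diffeomorphism is connected sum with the twisted sphere $\Sigma_\psi$.

Write $\mathrm{OB}(h^k)$ for the open book with page $W$ and monodromy $h^k$. Then $\mathrm{OB}(h^{\pm1})=S^7$. The manifold $\mathrm{OB}(h^5)$ is the 5-fold cyclic cover of $S^7$ branched along the binding, which is $\Sigma(2,2,2,3,5)$. Therefore
$$\pm\Sigma_M=\mathrm{OB}(h^5)=\mathrm{OB}(h^{-1})\,\#\,\Sigma_\psi=\Sigma_\psi.\qquad∎$$

Regluing by $h^{6k}$ is the same as twisting along $12k$ horizontal diagonals at consecutive heights. By Proposition 4.3, $\Sigma\,\#\,k(\pm\Sigma_M)$ has a symplectic foliation for every $k\ge0$. These manifolds exhaust $\Theta_7$, and one of them is the standard $S^7$. This proves Theorem A. ∎

## 7. Cancelling pairs, and Theorems B and C

Let $n\in\{2,3\}$ and $\epsilon=(-1)^{n+1}$. A *handlebody* is $D^{2n+2}$ with $(n+1)$-handles attached. Its middle homology carries an $\epsilon$-symmetric intersection form. For $n=3$ it also carries the homomorphism $p=\frac12p_1$, which satisfies $u\cdot u\equiv p(u)\bmod2$. For $n=2$ put $p=0$.

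By Wall [W], these data classify handlebodies up to diffeomorphism, and all such data occur. Orthogonal sum corresponds to boundary connected sum. The boundary is a homotopy sphere exactly when the form is unimodular.

Call an integer matrix *even* if it has the form $G^T+\epsilon G$ with $G$ integral. For an even matrix $Q$, let $H_Q$ be the handlebody with form $Q$ and $p=0$.

**Proposition 7.1.** *For every even $r\times r$ matrix $Q$, the manifold $\partial H_Q$ admits a symplectic foliation.*

*Proof.* We have obtained $S^{2n+1}$ from $Z_{2n-1}$ by twisting. We may place those twists at heights below $\frac18$; for $n=2$ there are none. Further twists along arcs at heights in $(\frac14,\frac12)$ are surgeries on a framed link in $S^{2n+1}$. They produce the boundary of a handlebody $H$, whose form we now prescribe.

*Arcs of type 0.* Take $r+2$ disjoint thickened arcs of type 0, with positive signs. Their handles span a lattice $\Lambda_0$. Choose a basis $u_1,\dots,u_{r+2}$ of it with $p(u_k)=0$ for $k>1$. Put
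$$Q'=\begin{pmatrix}p(u_1)&1\\ \epsilon&0\end{pmatrix}\oplus Q .$$

*Cancelling pairs of type 1.* Take $r+3$ further disjoint thickened arcs, of type 1. Replace each by two parallel copies, in nearby levels of its box, with opposite signs. Their handles span a lattice $\Lambda_1$ of rank $2(r+3)$. Since $\tau\tau^{-1}=\mathrm{id}$, these twists alone return the sphere. Hence $\Lambda_1$ is unimodular.

The two handles of a pair are mirror images. Their cores and the cylinder between their attaching spheres form an embedded sphere. Let $x_j$ be its class, for the $j$-th pair. Its normal bundle is the double of a bundle over a disc, so it is trivial. Thus $x_j\cdot x_j=0$ and $p(x_j)=0$. Also $x_j$ is orthogonal to the handles of all other pairs, since the cylinder misses their attaching spheres.

Let $z_j$ be the class of one handle of the $j$-th pair. The $x_j$ and $z_j$ form a basis of $\Lambda_1$, and unimodularity forces $z_j\cdot x_j=\pm1$.

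The kernel of $p$ on the span of the $z_j$ is a direct summand of rank at least $r+2$. Choose $y_1,\dots,y_{r+2}$ forming part of a basis of this kernel. After changing basis in the span of the $x_j$, we have
$$y_k\cdot x_l=\delta_{kl},\qquad x_k\cdot x_l=0,\qquad p(x_k)=p(y_k)=0.$$

The matrix $(u_k\cdot u_l-y_k\cdot y_l-Q'_{kl})$ is even. For $n=2$ this holds because it is skew. For $n=3$ it follows from $u\cdot u\equiv p(u)\bmod 2$. Write it as $G^T+\epsilon G$, and define $\xi:\Lambda_0\to\Lambda_1$ by
$$\xi(u_k)=y_k+\sum_lG_{kl}\,x_l.$$
Then
$$p\circ\xi=0,\qquad u_k\cdot u_l-\xi(u_k)\cdot\xi(u_l)=Q'_{kl}.\tag{4}$$

*Linking the two families.* Move the thickened arcs of type 0 by an isotopy in $\mathcal O$, at heights in $(\frac14,\frac12)$. Fix their end segments, but allow them to pass through the arcs of type 1. Each family of framed spheres changes only by an isotopy. So the form and $p$ are unchanged on each of $\Lambda_0$ and $\Lambda_1$.

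When an arc of type 0 passes through an arc of type 1, the two spheres cross at exactly one point, transversally, by (3). Their linking number changes by $\pm1$. Both signs occur, according to the direction in which one arc is wound around the other. The pairing between $\Lambda_0$ and $\Lambda_1$ can therefore be chosen arbitrarily. Choose it so that
$$u\cdot w=\xi(u)\cdot w\qquad(u\in\Lambda_0,\ w\in\Lambda_1).$$

The orthogonal complement of $\Lambda_1$ now has basis $u_k-\xi(u_k)$. By (4), its form is $Q'$, and $p$ vanishes on the summand $Q$. The remaining $2\times2$ block and $\Lambda_1$ are unimodular. By Wall's classification,
$$\partial H\cong\partial H_Q\,\#\,\Sigma'$$
for some homotopy sphere $\Sigma'$.

For $n=2$, $\Sigma'=S^5$. For $n=3$, remove $\Sigma'$ by Lemma 6.1, twisting at heights in $(\frac18,\frac14)$. Thus $\partial H_Q$ is obtained from $Z_{2n-1}$ by twisting along disjoint thickened arcs, and Proposition 4.3 applies. ∎

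**Proof of Theorem B.** Let $M$ be 2-connected and bound a parallelizable 8-manifold. By framed surgery we may take this 8-manifold to be 3-connected [KM]. Since its boundary is 2-connected, its reduced homology is free and concentrated in degree 4. By Smale's theorem on minimal handle decompositions it is a handlebody. It has $p=0$, so it is some $H_Q$, and Proposition 7.1 applies.

The link of an isolated hypersurface singularity in $\mathbb C^5$ is 2-connected and bounds its parallelizable Milnor fibre. ∎

**Proof of Theorem C.** A symplectic foliation defines an almost contact structure.

For the converse we use the classification of Smale and Barden [Sm, Ba], as summarized in [GT, §2.1]. A closed simply connected almost contact 5-manifold is determined by $H_2$ and by whether it is spin. The group $H_2$ has the form $\mathbb Z^k\oplus A\oplus A$ with $A$ finite, and $k\ge1$ in the non-spin case.

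Every such group is the cokernel of a skew matrix $Q$. The manifold $\partial H_Q$ is simply connected and spin, with $H_2=\operatorname{coker}Q$. So Proposition 7.1 covers all the spin manifolds.

Now let $M'$ be one of these foliated spin manifolds. Choose a closed transversal, which exists by compactness. By the parametric Darboux theorem it has a neighbourhood $S^1\times B^4$ with the standard symplectic form on each plaque. Blow up the centre of each ball symplectically, by the same small amount.

The result has a symplectic foliation. By van Kampen and Mayer–Vietoris, it is simply connected with second homology $H_2(M')\oplus\mathbb Z$. It is not spin, since $w_2$ is nonzero on an exceptional sphere. By the classification, this gives all the non-spin manifolds. ∎
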